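\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sfE}{\mathsf E}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfL}{\mathsf L}
\newcommand{\sfk}{\mathsf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\hb}{\hat\beta}
\newcommand{\bq}{\bar q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
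\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[The lower tail of two-dimensional directed polymers]{Negative moments and the complete lower tail of two-dimensional directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute, to leading logarithmic order, every negative moment of the partition function $Z_N$ of the two-dimensional directed polymer in a Gaussian environment. The formula is uniform in the order of the moment and holds up to and including the critical window. It is an integral over time scales of a repulsive Gross--Pitaevskii energy, plus a lattice term. We deduce the lower tail of $\log Z_N$ at all large depths $t$, with sharp constants. It is Gaussian for $t\ll\log N$ in the subcritical regime, has a non-quadratic large deviation rate at $t\asymp\log N$, is cubic up to $t\asymp(\log N)^2$, and is quadratic beyond. We also obtain the lower large deviations of local averages of the critical stochastic heat flow, and show that the threshold $(\log N)^{1/3}$, found by Liu for collision times of many walks, holds for negative orders as well. The proofs combine an entropy inequality derived from Gaussian convexity with a nonlinear change of measure.
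\end{abstract}
\maketitle

\section{Introduction}

This paper determines how unlikely it is for the partition function of the two-dimensional directed polymer to be small. Its positive integer moments are exponential moments of collision times of planar random walks. They have been studied for a growing number of walks in order to learn how far log-normal behaviour extends into the upper tail. The lower tail is governed by moments of negative order, for which there is no expansion in collisions. We compute all of these moments. This shows where log-normality ends in the lower tail and what replaces it.

Let $S$ be a simple random walk on $\bbZ^2$ started at the origin, with law $\sfP$. Let $(\omega_{n,x})$ be independent standard Gaussian variables, with law $\bbP$. For $\beta>0$ put
\[
 \cH_{m,n}(S):=\sum_{m<i\le n}\Big(\beta\omega_{i,S_i}-\frac{\beta^2}2\Big),\qquad
 Z_N:=\sfE\big[e^{\cH_{0,N}(S)}\big],\qquad L:=\log N.
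\]
If $\sfL^{i,j}_{m,n}$ is the number of times in $(m,n]$ at which two independent copies $S^i,S^j$ coincide, then
\[
 \bbE[Z_N^h]=\sfE^{\otimes h}\Big[\exp\Big(\beta^2\sum_{i<j}\sfL^{i,j}_{0,N}\Big)\Big],\qquad h\in\mathbb N.
\]
The \emph{subcritical regime} is $\beta=\hb\sqrt{\pi/L}$ with $\hb\in(0,1)$ fixed. In this regime we write $\lambda^2:=\log\frac1{1-\hb^2}$.

\begin{theoremA}[Caravenna--Sun--Zygouras \cite{CSZ17,CSZ20}]
In the subcritical regime $\log Z_N$ converges in law to $\mathcal N(-\lambda^2/2,\lambda^2)$. Moreover $\bbP(\log Z_N\le-t)\le Ce^{-t^2/C}$ for all $t>0$, with $C$ independent of $N$.
\end{theoremA}

The log-normal limit suggests that $\bbE[Z_N^h]\approx e^{\lambda^2h(h-1)/2}$. For fixed $h$ this follows from the asymptotic independence of the collision times \cite{LZ}. On the logarithmic scale it holds for $h$ up to a multiple of $\sqrt L$, by work of Cosco and Zeitouni \cite{CZ1,CZ2} and of Cosco and Nakajima \cite{CN}. Liu found the order at which the ratio of the two sides stops converging to one.

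\begin{theoremB}[Liu \cite{Liu}]
Let $\hb$ be small and $h=h_N\in\mathbb N$. Then $\bbE[Z_N^h]\,e^{-\lambda^2h(h-1)/2}$ tends to $1$ if $h\ll L^{1/3}$. Its lower limit exceeds $1$ if $cL^{1/3}\le h\ll\sqrt{L/\log L}$ for some $c>0$.
\end{theoremB}

Here and below $x\ll y$ means $x/y\to0$. For negative orders, the best available bound comes from convexity.

\begin{theoremC}[Chen \cite{Chen}, Liu--Xie \cite{LX}]
Let $g$ be a standard Gaussian vector and $F$ a convex Lipschitz function. Then $r\mapsto r^{-1}\log\bbE e^{rF(g)}$, extended continuously at $0$, is convex on $\bbR$. Consequently
\[
 q\longmapsto\frac{\log\bbE[Z_N^{-q}]}{q(q+1)}
\]
is nonincreasing on $(0,\infty)$ and is at most $\frac12\log\bbE[Z_N^2]$.
\end{theoremC}

Liu and Xie also proved that, for local averages of the critical stochastic heat flow and \emph{fixed} $q$, the resulting bound on the moment is sharp up to a constant factor. We know of no matching bounds for $q\to\infty$.

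To state our results, set
\[
 \sigma^2:=e^{\beta^2}-1,\qquad\Theta:=\pi/\sigma^2,\qquad u(n):=\Theta-\log n,\qquad\vartheta:=u(N).
\]
The number $\pi/u(n)$ is the effective disorder strength at time scale $n$. We fix $A\ge1$ and assume
\begin{equation}\label{eq:window}
 -A\le\vartheta\le AL.
\end{equation}
This covers the subcritical regime ($\vartheta\asymp L$), the \emph{critical window} ($\vartheta$ bounded, which includes $\hb=1$), and everything in between. For $a>0$ define the Gross--Pitaevskii energy
\begin{equation}\label{eq:GP}
 \cE(a):=\inf_{\|\phi\|_{L^2(\bbR^2)}=1}\Big\{\cQ(\phi)+2\pi a\int\phi^4\Big\},\qquad
 \cQ(\phi):=\int\Big(\frac12|\nabla\phi|^2+\frac{|y|^2}8\phi^2-\frac12\phi^2\Big)\dd y.
\end{equation}
It behaves like $a/2$ for small $a$ and like $\frac23\sqrt a$ for large $a$. Finally, let
\[
 \Phi_N(x):=\int_\vartheta^{\vartheta+L}\cE\Big(\frac x{u\vee1}\Big)\dd u+\frac{c_\star\beta^2}2\,x,\qquad c_\star:=\frac{\pi^2}6-1.
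\]

\begin{theorem}[Negative moments]\label{thm:mom}
As $N\to\infty$, uniformly over $\beta$ satisfying \eqref{eq:window} and over all $q>0$,
\[
 \log\bbE[Z_N^{-q}]=(1+o(1))\,q\,\Phi_N(q+1).
\]
\end{theorem}

For $\hb\in(0,1]$ and $\alpha,x>0$ put
\[
 \mathsf f_{\hb}(\alpha):=\int_0^1\cE\Big(\frac{\alpha\hb^2}{1-\hb^2s}\Big)\dd s,\qquad
 J_{\hb}(x):=\sup_{\alpha>0}\alpha\big(x-\mathsf f_{\hb}(\alpha)\big).
\]

\begin{theorem}[Lower tail]\label{thm:tail}
Assume \eqref{eq:window} and let $t=t_N\gg\Phi_N(1)$. Then
\[
 -\log\bbP(\log Z_N\le-t)=(1+o(1))\,I_N(t),\qquad I_N(t):=\sup_{q>0}q\big(t-\Phi_N(q+1)\big).
\]
In the subcritical regime,
\[
 I_N(t)\sim\begin{cases}
 t^2/(2\lambda^2),&1\ll t\ll L,\\[1mm]
 L^2J_{\hb}(x),&t\sim xL,\ x>0,\\[1mm]
 \dfrac{\hb^2}{12\big(1-\sqrt{1-\hb^2}\big)^2}\,\dfrac{t^3}L,&L\ll t\ll L^2,\\[4mm]
 t^2/(2c_\star\beta^2),&t\gg L^2.
 \end{cases}
\]
In the critical window the last three lines hold with $\hb=1$. The first is replaced by $t^2/(2\log(L/t))$ for $\log L\ll t\ll L$.
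\end{theorem}

We have $\cE(a)<a/2$ for all $a>0$. Hence, in the subcritical regime, the log-normal formula for $\bbE[Z_N^{-q}]$ is correct on the logarithmic scale exactly when $q\ll L$. At the level of ratios it fails much earlier. The threshold is that of Theorem~B, but the deviation has the opposite sign.

\begin{theorem}[Log-normal threshold]\label{thm:third}
In the subcritical regime let $\mathcal R_N(q):=\bbE[Z_N^{-q}]\,e^{-\lambda^2q(q+1)/2}$. There are $c,C>0$, depending only on $\hb$, such that for large $N$ and $1\le q\le L$,
\[
 -C\,\frac{q^3+q^2\log L}L\le\log\mathcal R_N(q)\le\frac{-cq^3+Cq^2\log L}L.
\]
For any sequence $q_N\ge1$, we have $\mathcal R_N(q_N)\to1$ if and only if $q_N\ll L^{1/3}$.
\end{theorem}

Let $\mathscr Z^\theta$ be the critical stochastic heat flow of \cite{CSZ23}. We normalise it so that $\bbE\mathscr Z^\theta_{0,1}(\dd x,\dd y)=g_1(y-x)\dd x\dd y$, where $g_r(x)=(2\pi r)^{-1}e^{-|x|^2/2r}$. Its local average is $\mathscr Z_r:=\iint g_r(x)\mathscr Z^\theta_{0,1}(\dd x,\dd y)$.

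\begin{theorem}[Stochastic heat flow]\label{thm:shf}
For all $\theta\in\bbR$ and $\alpha,x>0$,
\[
 \lim_{r\downarrow0}\frac{\log\bbE\big[\mathscr Z_r^{-\alpha\log(1/r)}\big]}{\log^2(1/r)}=\alpha\,\mathsf f_1(\alpha),\qquad
 \lim_{r\downarrow0}\frac{\log\bbP(\mathscr Z_r\le r^x)}{\log^2(1/r)}=-J_1(x).
\]
\end{theorem}

The main work lies in two bounds for the partition function with the disorder switched on after time $M$. Put
\[
 Z_{M,N}:=\sfE\big[e^{\cH_{M,N}(S)}\big],\qquad\Lambda:=\log\frac N{M\vee1},\qquad\bq:=q+1,\qquad
 \cG:=\int_\vartheta^{\vartheta+\Lambda}\cE\Big(\frac{\bq}{u\vee1}\Big)\dd u.
\]
In both bounds we assume that $q>0$, that $-A\le\vartheta\le A\Lambda$, and that one of the following holds:
\[
 \text{(I)}\quad M=0\text{ and }\bq\le\Lambda^4;\qquad\qquad
 \text{(II)}\quad M\ge e^\Lambda\text{ and }\bq\le\Lambda^2.
\]

\begin{theorem}[Upper bound]\label{thm:ub}
As $\Lambda\to\infty$, uniformly in the other parameters,
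\[
 \frac1q\log\bbE[Z_{M,N}^{-q}]\le(1+o(1))\Big(\cG+\frac{c_\star\beta^2\bq}2\ind_{M=0}\Big).
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lb}
There is $C=C(A)$ such that for $\Lambda\ge\Lambda_0(A)$,
\[
 \frac1q\log\bbE[Z_{M,N}^{-q}]\ge\int_{\vartheta+C\log\Lambda}^{\vartheta+\Lambda-C\log\Lambda}\cE\Big(\frac{\bq}u\Big)\dd u
 +\Big(c_\star-\frac1\Lambda\Big)\frac{\beta^2\bq}2\ind_{M=0}-\frac1\Lambda.
\]
\end{theorem}

\subsection{Proof strategy}
In Section~\ref{sec:ent} we show that for every law $\nu$ on paths that is equivalent to $\sfP$,
\[
 \frac1q\log\bbE[Z_N^{-q}]\le\Ent(\nu\,|\,\sfP)+\frac{q+1}2\log\nu^{\otimes2}\big[e^{\beta^2\sfL^{1,2}_{0,N}}\big].
\]
Thus every negative moment is bounded through the collisions of only two walks, which may spread out at an entropy cost. Suppose that $\nu$ keeps the diffusively rescaled walk distributed as $\phi^2$. Per unit of $\log n$, the two terms then cost $\cQ(\phi)$ and $2\pi\frac{q+1}{u(n)}\int\phi^4$, which explains \eqref{eq:GP}. At time $n$ the walk cannot spread over more than $(n+1)^2$ sites, which explains $c_\star=\sum_{n\ge1}(n+1)^{-2}$. We construct $\nu$ in Section~\ref{sec:ub}. Its drift is decided well before it is applied, so collision probabilities can be read off from the local limit theorem for independent variables.

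For the lower bound, in Section~\ref{sec:lb}, we tilt the environment. A shift of its mean would only see the bare strength $\beta^2$. We tilt instead by spatial averages of partition functions of thin time slabs, which see the effective strength $\pi/u(n)$. Under the tilt the walk is killed at a rate that we are free to prescribe. The rate $4\pi a\phi^2$, where $\phi$ minimises \eqref{eq:GP}, gives a matching bound. Theorems \ref{thm:mom}--\ref{thm:shf} are proved in Section~\ref{sec:main}.

\subsection{Connection to weak noise theory and the Bose gas}
In one dimension the lower tail of the KPZ equation was obtained from exact formulas \cite{CG,Tsai}. In higher dimensions, optimal fluctuations with scale-dependent parameters were studied non-rigorously by Kolokolov and Korshunov \cite{KK}. Le Doussal \cite{LD} recently argued, by resumming diagrams, that \emph{macroscopic averages} of the subcritical two-dimensional partition function have large deviations at speed $L$. In his description they are governed by a nonlinear Schr\"odinger system with a renormalised coupling. Our formula agrees with that picture, with $L$ scales each contributing order $L$. Mean-field functionals with a logarithmic coupling are familiar from the planar Bose gas \cite{LSY2,HS}. Changes of measure that are nonlinear in the disorder were used to bound the free energy in \cite{BL,BCT}.

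Our arguments use that the environment is Gaussian, and they do not address the upper tail.

\subsection{Conventions}
We apply the map $(x_1,x_2)\mapsto(x_1+x_2,x_1-x_2)$. From now on the steps of $S$ are therefore uniform on $\{-1,1\}^2$, and $S_n\in\bbZ^2_n:=(n+2\bbZ)^2$. With $p_n(x):=\sfP(S_n=x)$ and $R_n:=\sum_{i=1}^np_{2i}(0)$, Stirling's formula gives
\[
 \sup_xp_n(x)\le\frac Cn,\qquad p_{2n}(0)\le\frac1{\pi n},\qquad\pi R_n=\log n+O(1).
\]
We write $\bar u(n):=u(n)\vee1$ and $\gamma:=g_1$. Constants $c,C$ may depend on $A$ and may change from line to line.

\section{The Gross--Pitaevskii energy}\label{sec:gp}

This section collects the deterministic facts that we need. The form $\cQ(\phi)=\frac12\int|\nabla\phi+\frac y2\phi|^2$ belongs to the operator $H=-\frac12\Delta+\frac18|y|^2-\frac12$. This operator has discrete spectrum, and its ground state is $\sqrt\gamma$, with eigenvalue $0$. Multiplication by $\sqrt\gamma$ identifies $H$ with $-\mathcal L$ on $L^2(\gamma)$, where $\mathcal L=\frac12\Delta-\frac12y\cdot\nabla$ is the Ornstein--Uhlenbeck generator.

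It is classical \cite{LSY1,LSY2} that \eqref{eq:GP} has a unique nonnegative minimiser $\phi_a$. It is smooth, positive, radial and radially nonincreasing. It satisfies
\begin{equation}\label{eq:EL}
 (H+V_a)\phi_a=\mu_a\phi_a,\qquad V_a:=4\pi a\phi_a^2,\qquad\mu_a=\cE(a)+\frac1{8\pi a}\int V_a^2\le2\cE(a).
\end{equation}
Since $\phi_a>0$, the number $\mu_a$ is the lowest eigenvalue of $H+V_a$, and it is simple.

\begin{lemma}\label{lem:gp}
\begin{enumerate}
\item[(i)] The function $\cE$ is concave and increasing, with $\frac a2-Ca^2\le\cE(a)<\frac a2$, and $\cE(a)\sim\frac23\sqrt a$ as $a\to\infty$.
\item[(ii)] For each $a$, the vector field $w_a:=\nabla\log(\phi_a/\sqrt\gamma)$ is bounded and Lipschitz.
\item[(iii)] For all $a$ and $y$, we have $(1+|y|^2)V_a(y)+(1+|y|)|\nabla V_a(y)|\le C(1+a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) $\cE$ is an infimum of increasing affine functions. The trial function $\sqrt\gamma$ gives the value $a/2$, and it does not solve \eqref{eq:EL}. From $\phi^4\ge2\gamma\phi^2-\gamma^2$ we get $\cE(a)\ge\inf\operatorname{spec}(H+4\pi a\gamma)-a/2$. By regular perturbation theory this is $a/2-O(a^2)$.

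Dropping the gradient term shows that $\cE(a)+\frac12$ is at least the minimum of $\int(\frac18|y|^2\rho+2\pi a\rho^2)$ over probability densities $\rho$. The minimiser is
\begin{equation}\label{eq:TF}
 \rho_a(y)=\frac{(\sqrt a-|y|^2/8)_+}{4\pi a},\qquad\text{with}\qquad\frac18\int|y|^2\rho_a=2\pi a\int\rho_a^2=\frac{\sqrt a}3.
\end{equation}
For the matching upper bound, test with $a^{-1/4}\phi(a^{-1/4}y)$, where $\phi$ is a smooth compactly supported approximation of $\sqrt{\rho_1}$.

(ii) Drop the index $a$. Put $f=\phi/\sqrt\gamma$ and $w=f'/f$, viewed as functions of $r=|y|$. Equation \eqref{eq:EL} reads $(r\gamma f')'=2r\gamma(V-\mu)f$. The right side has integral zero because $\langle\sqrt\gamma,H\phi\rangle=0$. Since $V-\mu$ is nonincreasing, it follows that $f'\ge0$. Also
\[
 r\gamma f'(r)=2\int_r^\infty s\sqrt\gamma\,(\mu-V)\phi\,\dd s\le2\mu\phi(r)\int_r^\infty s\sqrt\gamma\,\dd s=4\mu\gamma(r)f(r).
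\]
Together with $\phi'\le0$, this gives $0\le w\le\min(r/2,4\mu/r)$. Hence $w$, $w/r$ and $w'=2(V-\mu)+rw-w^2-w/r$ are all bounded.

(iii) At the origin $\Delta\phi\le0$, so $V\le\mu+\frac12\le a+\frac12$. Monotonicity and $\int V=4\pi a$ give $r^2V\le4a$. Finally $|V'|=V|2w-r|\le rV$.
\end{proof}

The next lemma says that a small set of scales never matters.

\begin{lemma}\label{lem:few}
We have $\cG\ge\Lambda\,\cE(\bq/(\vartheta+\Lambda))\ge c$. Uniformly in $\bq\ge1$, a subset of $[\vartheta,\vartheta+\Lambda]$ of measure at most $\log^2\Lambda$ contributes $o(\cG)$ to the integral defining $\cG$.
\end{lemma}

\begin{proof}
The integrand is nonincreasing in $u$. This gives the first claim, and shows that the worst subset is $[\vartheta,\vartheta+\log^2\Lambda]$. By concavity, $(u\vee1)\cE(\bq/(u\vee1))$ is nondecreasing in $u$. So the share of this interval in $\cG$ is at most its share in $\int_\vartheta^{\vartheta+\Lambda}\dd u/(u\vee1)$, which is $O(\log\log\Lambda/\log\Lambda)$.
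\end{proof}

\section{An entropy inequality}\label{sec:ent}

The following inequality holds for every $\beta$ and $N$. For $\nu=\sfP$ it is the bound of Liu and Xie.

\begin{proposition}\label{prop:ent}
Let $\nu$ be a law on paths of length $N$ with $\dd\nu/\dd\sfP=e^f>0$, and let $\Ent(\nu\,|\,\sfP):=\nu[f]$. Then for all $q>0$,
\[
 \frac1q\log\bbE[Z_{M,N}^{-q}]\le\Ent(\nu\,|\,\sfP)+\frac{q+1}2\log\nu^{\otimes2}\big[e^{\beta^2\sfL^{1,2}_{M,N}}\big].
\]
\end{proposition}

\begin{proof}
The function $F(\omega,s):=\log\sfE[e^{sf(S)+\cH_{M,N}(S)}]$ depends on finitely many variables, and it is jointly convex and Lipschitz. Put $\Psi(s,r):=r^{-1}\log\bbE e^{rF(\omega,s)}$. We claim that $r\mapsto\Psi(s_0+s_1r,r)$ is convex for all real $s_0,s_1$.

Let $g$ be one more independent standard Gaussian variable. Apply Theorem~C to the convex function $F(\omega,s_0+\eps s_1g)+g/\eps$. After a shift of $g$ by $r/\eps$, it says that
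\[
 r\longmapsto\frac r{2\eps^2}+\frac1r\log\bbE\,e^{rF(\omega,\,s_0+s_1r+\eps s_1g)}
\]
is convex. Subtracting the linear term and letting $\eps\to0$ proves the claim.

We use the line $s=(r+q)/(q+2)$ at the three points $r=-q,1,2$. This gives
\[
 (q+2)\,\Psi\Big(\frac{q+1}{q+2},1\Big)\le\Psi(0,-q)+(q+1)\Psi(1,2).
\]
The left side equals $(q+2)\log\nu[e^{-f/(q+2)}]$, which is at least $-\nu[f]$ by Jensen's inequality. On the right, $\Psi(0,-q)=-\frac1q\log\bbE[Z_{M,N}^{-q}]$ and $\Psi(1,2)=\frac12\log\nu^{\otimes2}[e^{\beta^2\sfL^{1,2}_{M,N}}]$.
\end{proof}

\section{An upper bound for negative moments}\label{sec:ub}

In this section we prove Theorem~\ref{thm:ub}. Subsection~\ref{ssec:block} constructs a nearly optimal drift on one block of time. Subsection~\ref{ssec:glue} joins the blocks, and Subsection~\ref{ssec:ren} sums the collisions of two copies of the resulting walk.

Fix $\eps\in(0,\frac18)$. In this section $C$ may depend on $\eps$, while the constant in $O(\eps)$ is absolute.

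\subsection{Delayed drifts on one block}\label{ssec:block}
A \emph{controlled walk} first samples some auxiliary variables. Given these and the past, the two coordinates of its $n$-th step are independent signs with mean vector $b_n\in[-1+\eps,1-\eps]^2$. We call it \emph{delayed} if $b_n$ is a function of the auxiliary variables and of the steps up to time $(1-\eps)n$. We write $P$ and $E$ for probability and expectation of controlled walks. By convexity and the chain rule for relative entropy, the law $\nu$ of the path satisfies
\begin{equation}\label{eq:cost}
 \Ent(\nu\,|\,\sfP)\le\Cost:=\frac12\sum_nE\big[|b_n|^2(1+|b_n|^2)\big].
\end{equation}

\begin{lemma}\label{lem:block}
There are an integer $T\ge4$ and a constant $C$, depending only on $\eps$, with the following property. For every $a>0$ and every integer $t\ge C(1+a)$ there is a delayed controlled walk $(X_n)_{t\le n\le Tt}$ with $X_t=0$ and $|b_n|^2\le C(1+\sqrt a)/n$, such that $\kappa_n:=\sum_xP(X_n=x)^2$ satisfies
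\begin{equation}\label{eq:block}
 \Cost+\frac{\pi a}2\Big(\sum_{2t<n\le Tt}\kappa_n+Tt\,\kappa_{Tt}\Big)\le(1+O(\eps))\,\cE(a)\log T.
\end{equation}
\end{lemma}

\begin{proof}
Choose $a_-<1<a_+$ so that $a/2\le(1+\eps)\cE(a)$ for $a\le a_-$, and $\frac23\sqrt a\le(1+\eps)\cE(a)$ for $a\ge a_+$. In each of the three ranges of $a$ we prove \eqref{eq:block} for all sufficiently large $T$.

\emph{Small $a$.} For $a\le a_-$ take $b_n=0$. Then $\kappa_n\le1/(\pi(n-t))$, so the left side of \eqref{eq:block} is at most $\frac a2(\log T+2)$.

\emph{Large $a$.} For $a\ge a_+$ let $\xi$ have the density $\rho_a$ of \eqref{eq:TF}, and put $b_n=\xi(\sqrt n-\sqrt{n-1})$. Since $|\xi|^2\le8\sqrt a$ and $t\ge C(1+a)$, we have $|b_n|\le\eps$. The inequality $(\sqrt n-\sqrt{n-1})^2\le\frac14\log\frac n{n-1}$ and \eqref{eq:TF} give $\Cost\le(1+\eps)\frac{\sqrt a}3\log T$. Lemma~\ref{lem:mix} and \eqref{eq:TF} give
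\[
 \frac{\pi a}2\kappa_n\le(1+\eps)^2\frac{\sqrt a}3\,\frac1{(\sqrt n-\sqrt t)^2}.
\]
The left side of \eqref{eq:block} is therefore at most $(1+\eps)^2\frac23\sqrt a\,(\log T+O(1))$.

\emph{Intermediate $a$.} Increasing $a$ by a factor of at most $1+\eps$ increases $\cE(a)$ by at most that factor. So it suffices to treat finitely many values of $a$. Fix one of them, and write $\phi=\phi_a$ and $w=w_a$.

We first work in continuous time. Let $(B_s)_{s\ge1}$ be a planar Brownian motion with $B_1=0$, and solve
\[
 U_s=B_s+\int_1^sv_r\,\dd r,\qquad v_s=s^{-1/2}w(U_s/\sqrt s).
\]
By Lemma~\ref{lem:gp}(ii), the map $B\mapsto v[B]$ is bounded, nonanticipating and continuous on $C([1,T])$. The process $e^{-\tau/2}U_{e^\tau}$ has generator $\frac12\Delta+\nabla\log\phi\cdot\nabla$. Its density at time $\tau$ is therefore
\[
 \frac{\phi(y)}{\phi(0)}\,e^{-\tau(H+V_a-\mu_a)}(0,y).
\]
Since $H+V_a$ has a spectral gap and $\phi\in L^2\cap L^\infty$, this density converges to $\phi^2$ in $L^1\cap L^2$. Let $\varrho_s$ be the density of $U_s$. Then, as $s\to\infty$,
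\[
 \frac s2E|v_s|^2\to\frac12\int|w|^2\phi^2=\cQ(\phi),\qquad s\|\varrho_s\|_2^2\to\int\phi^4.
\]

Next we delay the drift. Put $\eta=1-2\eps$ and $\tilde v_s=\eta v_{\eta s}\ind_{\eta s\ge1}$, and let $\tilde\varrho_s$ be the density of $\tilde U_s:=B_s+\int_1^s\tilde v_r\dd r$. For $s\ge2$ we have $\tilde U_s=U_{\eta s}+(B_s-B_{\eta s})$, a sum of two independent variables. Hence $\|\tilde\varrho_s\|_2\le\min(\|\varrho_{\eta s}\|_2,C)$. For large $T$ we obtain
\begin{equation}\label{eq:cont}
 \frac12\int_1^TE|\tilde v_s|^2\dd s+2\pi a\Big(\int_2^T\|\tilde\varrho_s\|_2^2\,\dd s+T\|\tilde\varrho_T\|_2^2\Big)\le(1+O(\eps))\,\cE(a)\log T.
\end{equation}

Finally we pass to the lattice. Let $B^t$ be the linear interpolation of $n/t\mapsto t^{-1/2}(X_n-\sum_{t<i\le n}b_i)$, and define recursively $b_n:=t^{-1/2}\tilde v_{n/t}[B^t]$. This uses only the steps up to time $\eta n+1$, so the walk is delayed when $t$ is large. Let $t\to\infty$ with $T$ fixed. By the martingale functional central limit theorem, $B^t$ converges in law to $B$. Thus $\Cost$ converges to the first term of \eqref{eq:cont}.

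Let $n/t\to s\in[2,T]$, and condition two independent copies $X,X'$ on their steps up to time $(1-\eps)n$. The remaining steps up to time $n$ are independent, with known means of size $O(t^{-1/2})$. The conditional mean of $t^{-1/2}(X_n-X_n')$ converges in law to the conditional mean $\zeta$ of $\tilde U_s-\tilde U_s'$ given the past up to time $(1-\eps)s$. Lemma~\ref{lem:llt} now gives
\[
 t\kappa_n=t\,P(X_n=X'_n)\longrightarrow E\Big[\frac{e^{-|\zeta|^2/(4\eps s)}}{\pi\eps s}\Big]=4\|\tilde\varrho_s\|_2^2.
\]
The last equality holds because $\|\tilde\varrho_s\|_2^2$ is the density of $\tilde U_s-\tilde U_s'$ at the origin. The same lemma gives $t\kappa_n\le C$. So the left side of \eqref{eq:block} converges to that of \eqref{eq:cont}.
\end{proof}

\subsection{Joining the blocks}\label{ssec:glue}
Let $t_0=\lceil\Lambda^5\rceil$ in case (I) and $t_0=M$ in case (II), and put $t_k=T^kt_0$. For each $k\ge1$ with $t_{k-1}<N$, the increments of our walk on $(t_{k-1},t_k]$ are those of Lemma~\ref{lem:block} with
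\[
 a=a_k:=\bq/\bar u(t_{k-1}).
\]
We call $(0,t_0]$ block $0$. The increments in different blocks are independent. We write $\kappa^{(k)}_n$ and $\Cost_k$ for the quantities of block $k$.

To define block $0$, let $a_0:=\bq/(\vartheta+\Lambda)$. In case (II), and in case (I) with $a_0\le1$, we use no drift, so that $\kappa^{(0)}_n\le1/n$. In case (I) with $a_0>1$ we put $n_1=\sqrt{a_0}$ and
\[
 b_n=\xi\min\big(1,\sqrt{n_1/n}\big),\qquad\xi\text{ uniform on }[-1+\eps,1-\eps]^2.
\]
Then $\Cost_0\le Cn_1\log\Lambda$. The identity $\int_0^1\binom nis^i(1-s)^{n-i}\dd s=\frac1{n+1}$ gives $\kappa^{(0)}_n\le(1-\eps)^{-2}(n+1)^{-2}$ for $n\le n_1$. Lemma~\ref{lem:mix} gives $\kappa^{(0)}_n\le C/(n_1n)$ for $n_1<n\le t_0$. In all cases,
\begin{equation}\label{eq:block0}
 \Cost_0+\frac{\pi a_0}2\Big(\sum_{M<n\le t_0}\kappa^{(0)}_n+t_0\kappa^{(0)}_{t_0}\Big)\le(1+O(\eps))\frac{c_\star\sigma^2\bq}2\ind_{M=0}+C\sqrt\Lambda\,\cE(a_0).
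\end{equation}
Here we used $\pi a_0=\sigma^2\bq$ in case (I), and $a_0\le C\Lambda$ in case (II). The last term is $o(\cG)$ by Lemma~\ref{lem:few}.

Let $\nu$ be the law of the resulting walk up to time $N$. Let $S,S'$ be independent copies of it, and let $\cF_m$ be generated by their first $m$ steps. Call a pair $m<n$ \emph{short} if $n\le T^2(m\vee t_0)$, and \emph{long} otherwise.

For short pairs, let $j=\min(n-m,\lceil\eps n\rceil)$. Condition on all auxiliary variables and on $\cF_{n-j}$. Since the walk is delayed, Lemma~\ref{lem:llt} applies to the last $j$ steps. For $i>t_0$ we have $|b_i|^2\le C\Lambda^2/i\le i^{-1/2}$. Therefore $\pi P(S_n=S_n'\,|\,\cF_m)\le K(m,n)$, where
\begin{equation}\label{eq:K}
 K(m,n):=\frac1{n-m}+\frac C{(n-m)^{3/2}}+\frac Cm\quad(m\ge t_0),\qquad K(m,n):=\frac C{n-m}\quad(m<t_0).
\end{equation}

For long pairs, define $\bar\kappa_n:=\kappa^{(0)}_n$ for $n\le t_0$, and for $k\ge1$
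\[
 \bar\kappa_n:=\kappa^{(k-1)}_{t_{k-1}}\quad(t_{k-1}<n\le2t_{k-1}),\qquad\bar\kappa_n:=\kappa^{(k)}_n\quad(2t_{k-1}<n\le t_k).
\]
Independent copies $X,X'$ of any lattice variable satisfy $P(X-X'=z)\le\sum_xP(X=x)^2$. We apply this to the increment in block $k-1$ or in block $k$, conditionally on all other blocks. This gives $P(S_n=S_n')\le\bar\kappa_n$ for all $n$. If $(m,n)$ is long and $n$ lies in block $k$, then $m\le t_{k-2}$. So the same argument gives $P(S_n=S'_n\,|\,\cF_m)\le\bar\kappa_n$.

\subsection{A renewal estimate}\label{ssec:ren}
The next lemma does not depend on the particular choices made above.

\begin{lemma}\label{lem:ren}
Let $S,S'$ be independent with law $\nu$, and divide the pairs $M<m<n\le N$ into short and long ones. Suppose that $P(S_n=S_n')\le\bar\kappa_n$ for all $n$. Suppose also that $P(S_n=S'_n\,|\,\cF_m)$ is at most $K(m,n)/\pi$ for short pairs, and at most $\bar\kappa_n$ for long pairs. Let $\mathcal Kf(m):=\sum_{n:(m,n)\text{ short}}K(m,n)f(n)$. If $f\ge0$ and $\Theta f-\mathcal Kf\ge1$ on $(M,N]$, then
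\[
 \log\nu^{\otimes2}\big[e^{\beta^2\sfL^{1,2}_{M,N}}\big]\le\pi\sum_{M<n\le N}\bar\kappa_nf(n).
\]
\end{lemma}

\begin{proof}
Expand $\prod_n(1+\sigma^2\ind_{S_n=S_n'})$ over increasing sequences of times, and bound each probability by successive conditioning. Cut each sequence at its long pairs. The pieces that start at $m$ have total weight at most $\sigma^2\bar\kappa_mG(m)$, where $G$ solves $G=1+\Theta^{-1}\mathcal KG$. Backward induction on $m$ gives $G\le\Theta f$. The expectation is therefore at most $\prod_m(1+\pi\bar\kappa_mf(m))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
We construct $f$, first for $m\ge t_0$. By \eqref{eq:K} there is $C_1$ such that for all $\Gamma\in[0,N]$,
\[
 \sum_{m<n\le T^2m}K(m,n)\,\frac nm\,e^{-\Gamma(n-m)/N}\le\log\min(m,N/\Gamma)+C_1.
\]
Let $f_1(m):=1/((u(m)-C_1)\vee1)$. Then $f_1(n)/f_1(m)\le n/m$ for $n>m$. The case $\Gamma=0$ gives $(\Theta-\mathcal K)f_1\ge(u-C_1)f_1$. The right side equals $1$ where $u\ge C_1+1$, and is at least $-A-C_1$ elsewhere.

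Let $f_2(m):=e^{-u(m)-\Gamma m/N}$ with $\Gamma=e^{A+C_1+1}$. Then $(\Theta-\mathcal K)f_2\ge(\vartheta+\log\Gamma-C_1)f_2\ge f_2$. Moreover $f_2\ge c$ where $u<C_1+1$. So for a large constant $C$, the function $f:=f_1+Cf_2$ satisfies $(\Theta-\mathcal K)f\ge1$, and
\begin{equation}\label{eq:f}
 f(m)\le\frac1{\bar u(m)}\Big(1+\frac C{\bar u(m)}\Big),\qquad t_0\le m\le N.
\end{equation}
In case (I) we also need $m<t_0$. There $\sum_nK(m,n)\le C\log\Lambda$. We let $f(m)$ be the larger of $1/(\Theta-C\log\Lambda)$ and $\max_{t_0\le n\le T^2t_0}f(n)$. Then $(\Theta-\mathcal K)f(m)\ge1$ and $f(m)=(1+o(1))/\Theta$.

Proposition~\ref{prop:ent}, \eqref{eq:cost} and Lemma~\ref{lem:ren} now give
\[
 \frac1q\log\bbE[Z_{M,N}^{-q}]\le\sum_{k\ge0}\Cost_k+\frac\pi2\sum_{M<n\le N}\bq f(n)\bar\kappa_n.
\]
For $n\le2t_0$ we have $\bq f(n)\le(1+o(1))a_0$. For $2t_{k-1}<n\le2t_k$, \eqref{eq:f} gives $\bq f(n)\le a_k(1+C/\bar u(t_{k-1}))$. By \eqref{eq:block} and \eqref{eq:block0}, for large $\Lambda$ the right side is at most
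\[
 (1+O(\eps))\bigg[\frac{c_\star\beta^2\bq}2\ind_{M=0}+\sum_{k\ge1}\Big(1+\frac C{\bar u(t_{k-1})}\Big)\cE(a_k)\log T\bigg]+o(\cG).
\]
By monotonicity, $\cE(a_k)\log T\le\int_{u(t_k)}^{u(t_{k-1})}\cE(\bq/(u\vee1))\dd u$. The last block may extend beyond $N$, but its term is at most $C$ times the preceding one. By Lemma~\ref{lem:few}, this block and the blocks with $u(t_{k-1})\le\log\Lambda$ contribute $o(\cG)$. The sum over $k$ is thus at most $(1+o(1))\cG$. Let $\Lambda\to\infty$ and then $\eps\to0$.
\end{proof}

\section{A lower bound for negative moments}\label{sec:lb}

In this section we prove Theorem~\ref{thm:lb}. For a positive random variable $X$, apply H\"older's inequality to $X^{q/\bq}=(XZ_{M,N})^{q/\bq}Z_{M,N}^{-q/\bq}$. This gives
\begin{equation}\label{eq:holder}
 \frac1q\log\bbE[Z_{M,N}^{-q}]\ge\frac{\bq}q\log\bbE\big[X^{q/\bq}\big]-\log\bbE[XZ_{M,N}].
\end{equation}
Our $X$ is a product of independent factors, one for each time slab. We construct them in Subsections~\ref{ssec:first} and \ref{ssec:slab}, and we estimate $\bbE[XZ_{M,N}]$ in Subsection~\ref{ssec:OU}.

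Let $k_0$ be a large absolute constant. We write $O^*(x)$ for a quantity bounded by $\Lambda^Cx$ for large $\Lambda$, where $C$ is absolute and does not depend on $k_0$. Define
\[
 n_0:=M\vee\lceil\Lambda^{6k_0}\rceil,\qquad\ell_j:=\lceil\Lambda^{-k_0}n_j\rceil,\qquad n_{j+1}:=n_j+\ell_j,\qquad\delta_j:=\log\frac{n_{j+1}}{n_j}\sim\Lambda^{-k_0}.
\]
Let $j_*$ be the last index with $n_{j_*}\le N$.

\subsection{The first steps}\label{ssec:first}
In case (II) put $X_{\rm in}=1$. In case (I), let $\bar\omega_n$ be the average of $\omega_{n,\cdot}$ over the $(n+1)^2$ sites that $S_n$ can reach. Put
\[
 X_{\rm in}:=\exp\Big(-\bq\beta\sum_{n=1}^{n_0}\bar\omega_n\Big),\qquad\mathsf v:=\beta^2\sum_{n=1}^{n_0}\frac1{(n+1)^2}\ge\beta^2\Big(c_\star-\frac1\Lambda\Big).
\]
Then $\bbE[X_{\rm in}^{q/\bq}]=e^{q^2\mathsf v/2}$. Also $\bbE[X_{\rm in}e^{\cH_{0,n_0}(S)}]=e^{\bq^2\mathsf v/2-\bq\mathsf v}$ for every path $S$. So this factor adds exactly
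\begin{equation}\label{eq:first}
 \frac{\bq q\mathsf v}2-\frac{\bq^2\mathsf v}2+\bq\mathsf v=\frac{\bq\mathsf v}2
\end{equation}
to the right side of \eqref{eq:holder}. This computation is valid for all $q>0$.

\subsection{A nonlinear tilt on one slab}\label{ssec:slab}
For $j<j_*$ we have $u(\ell_j)=u(n_j)+k_0\log\Lambda+o(1)$. This tends to infinity and is at most $C\Lambda$, so Lemma~\ref{lem:23} applies with $\ell=\ell_j$. With the constant $C_2$ of that lemma, put
\[
 a_j:=\frac{\bq}{u(\ell_j)+C_2}\in[c/\Lambda,\Lambda^4].
\]

\begin{lemma}\label{lem:slab}
Fix $j<j_*$. Write $n,\ell,\delta,a$ for $n_j,\ell_j,\delta_j,a_j$, and let $V=V_a$. There is a positive function $X_j$ of the environment in $(n,n+\ell]$ such that
\begin{equation}\label{eq:slab1}
 \frac{\bq}q\log\bbE\big[X_j^{q/\bq}\big]\ge-\frac\delta{8\pi a}\int V^2-\delta\Lambda^{-3}.
\end{equation}
Moreover $\sfk_j(S):=1-\bbE[X_je^{\cH_{n,n+\ell}(S)}]$ takes values in $[0,1]$. For a walk started from $S_n=x$, uniformly in $x\in\bbZ_n^2$,
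\begin{equation}\label{eq:slab2}
 \sfE_x[\sfk_j]=\delta V(x/\sqrt n)+O^*(\delta^{3/2}),\qquad\sfE_x[\sfk_j^2]=O^*(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\bbZ^2_n$ let $Z(x):=\sfE_x[e^{\cH_{n,n+\ell}(S)}]$. By Lemma~\ref{lem:23},
\[
 \Cov(Z(x),Z(x'))=\chi\,\varpi(x-x'),\qquad\chi\ge\pi\ell a/\bq,
\]
where $\varpi$ is a mixture of the kernels $p_{2m}$ with $m\le\ell$. Let $\eta:=\Lambda^{-10}$ and $\psi(y):=(y\wedge\eta)\vee(-\eta)$. Define
\[
 Y:=\frac\delta\chi\sum_{x\in\bbZ^2_n}V(x/\sqrt n)\big(Z(x)-1\big),\qquad X_j:=1-\psi(Y)+\bbE\psi(Y).
\]
The series converges in $L^2$, because $V$ is integrable and radially nonincreasing.

By Lemma~\ref{lem:gp}(iii), $\frac4n\sum_xV(x/\sqrt n)^2=\int V^2+O^*(n^{-1/2})$. Young's inequality and $\delta\le\ell/n$ then give
\begin{equation}\label{eq:varY}
 \Var Y\le\frac{\delta^2}\chi\sum_xV(x/\sqrt n)^2\le\frac{\delta\bq}{4\pi a}\Big(\int V^2+O^*(n^{-1/2})\Big)=O^*(\delta).
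\end{equation}
We have $\bbE X_j=1$, $|X_j-1|\le2\eta$ and $\Var X_j\le\Var Y$. By Taylor's formula,
\[
 \frac{\bq}q\log\bbE\big[X_j^{q/\bq}\big]\ge-\frac{1+C\eta}{2\bq}\Var Y.
\]
Since $\frac1{8\pi a}\int V^2\le\cE(a)\le\Lambda^4$, this proves \eqref{eq:slab1}.

Weighting $\bbP$ by $e^{\cH_{n,n+\ell}(S)}$ adds $\beta$ to $\omega$ along $S$. This changes $Y$ into $Y+D$, where
\[
 D=\frac\delta\chi\sum_{x'}V(x'/\sqrt n)\,\sfE'_{x'}\Big[e^{\cH_{n,n+\ell}(S')}\big(e^{\beta^2\sfL(S,S')}-1\big)\Big]\ge0.
\]
Here $\sfE'_{x'}$ averages over a second walk $S'$, and $\sfL(S,S')$ counts collisions in the slab. Hence $\sfk_j(S)=\bbE[\psi(Y+D)-\psi(Y)]$, which lies between $0$ and $\min(2\eta,\bbE D)$. Lemma~\ref{lem:gp}(iii) and the three-walk bound \eqref{eq:three} give
\begin{align*}
 \sfE_x\bbE D&=\delta\sum_{x'}\varpi(x'-x)V(x'/\sqrt n)=\delta V(x/\sqrt n)+O^*(\delta^{3/2}),\\
 \sfE_x\bbE D^2&\le C\big(\delta\|V\|_\infty\ell/\chi\big)^2=O^*(\delta^2).
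\end{align*}
The truncation is inactive when $|Y|+D\le\eta$. Therefore
\[
 0\le D-\big(\psi(Y+D)-\psi(Y)\big)\le D(|Y|+D)/\eta.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:varY}, the right side has mean $O^*(\delta^{3/2})$. This proves \eqref{eq:slab2}.
\end{proof}

\subsection{Comparison with a killed Ornstein--Uhlenbeck process}\label{ssec:OU}

\begin{lemma}\label{lem:OU}
If $k_0$ is large enough, then for large $\Lambda$,
\[
 \log\sfE\Big[\prod_{j<j_*}(1-\sfk_j(S))\Big]\le-\sum_{j<j_*}\delta_j\mu_{a_j}+\Lambda^{-2}.
\]
\end{lemma}

\begin{proof}
Define $F_{j_*}=1$ and $F_j=e^{\delta_j(\mathcal L-V_{a_j})}F_{j+1}$. The operator applied here has norm $e^{-\delta_j\mu_{a_j}}$ on $L^2(\gamma)$. Hence
\begin{equation}\label{eq:norm}
 \int F_0\,\gamma\le\exp\Big(-\sum_{j<j_*}\delta_j\mu_{a_j}\Big).
\end{equation}
Two Ornstein--Uhlenbeck processes driven by the same noise approach each other at rate $e^{-s/2}$. By the Feynman--Kac formula, $\log F_j$ is therefore Lipschitz with constant $2\max_i\|\nabla V_{a_i}\|_\infty=O^*(1)$. The same formula gives $e^{-O^*(1)}\le F_j\le1$.

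We claim that, uniformly in $x\in\bbZ^2_{n_j}$ and with $y=x/\sqrt{n_j}$,
\begin{equation}\label{eq:step}
 \sfE_x\big[(1-\sfk_j)F_{j+1}(S_{n_{j+1}}/\sqrt{n_{j+1}})\big]=\big(1+O^*(\delta_j^{3/2})\big)F_j(y).
\end{equation}
Write $\delta=\delta_j$, $V=V_{a_j}$, $\bar y=e^{-\delta/2}y$ and $\mathsf r(z)=F_{j+1}(\bar y+z)/F_{j+1}(\bar y)$. The rescaled walk ends at $\bar y+\zeta$, where $\zeta=(S_{n_{j+1}}-x)/\sqrt{n_{j+1}}$. The Ornstein--Uhlenbeck process $(O_s)_{s\le\delta}$ started at $y$ ends at $\bar y+\zeta'$, where $\zeta'$ is centred Gaussian. Both $\zeta$ and $\zeta'$ have covariance $(\ell_j/n_{j+1})\mathrm{Id}$ and are sub-Gaussian on that scale. So $\mathsf r(\zeta)-1$ and $\mathsf r(\zeta')-1$ are $O^*(\delta^{1/2})$ in $L^2$.

By \eqref{eq:slab2}, the left side of \eqref{eq:step} divided by $F_{j+1}(\bar y)$ is
\[
 E\,\mathsf r(\zeta)-\delta V(y)+O^*(\delta^{3/2}).
\]
Lemma~\ref{lem:gp}(iii) bounds $(1+|z|)|\nabla V(z)|$. It follows that $V(O_s)-V(y)=O^*(\delta^{1/2})$ in $L^2$, uniformly in $y$ and $s\le\delta$. Thus
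\[
 F_j(y)/F_{j+1}(\bar y)=E\,\mathsf r(\zeta')-\delta V(y)+O^*(\delta^{3/2})=1+o(1).
\]
The Skorokhod embedding of each coordinate couples $\zeta$ and $\zeta'$ so that $E|\zeta-\zeta'|^2\le C\sqrt{\ell_j}/n_j\le C\delta^3$. So $E\,\mathsf r(\zeta)-E\,\mathsf r(\zeta')=O^*(\delta^{3/2})$, and \eqref{eq:step} follows.

Since $\sum_j\delta_j\le\Lambda$, iterating \eqref{eq:step} gives
\[
 \sfE\Big[\prod_{j<j_*}(1-\sfk_j)\Big]\le e^{O^*(\Lambda^{-k_0/2})}\,\sfE\big[F_0(S_{n_0}/\sqrt{n_0})\big].
\]
Let $n=n_0$ and $y=x/\sqrt n$ with $x\in\bbZ_n^2$. For $|y|\le n^{1/8}$, Stirling's formula gives $p_n(x)=\frac4n\gamma(y)(1+O(n^{-1/2}))$. On the lattice cell of area $4/n$ around such a $y$, the function $\log(F_0\gamma)$ varies by $O^*(n^{-3/8})$. The remaining $y$ have total probability at most $4e^{-n^{1/4}/4}$, which is negligible compared with $n^{-1}\inf F_0$ when $k_0$ is large. So the last expectation is at most $(1+O^*(n^{-3/8}))\int F_0\gamma$. Now apply \eqref{eq:norm}.
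\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take $X=X_{\rm in}\prod_{j<j_*}X_j$ in \eqref{eq:holder}. For a fixed path, the expectation over the environment factorises over the slabs. By \eqref{eq:first}, \eqref{eq:slab1} and Lemma~\ref{lem:OU},
\[
 \frac1q\log\bbE[Z_{M,N}^{-q}]\ge\frac{\bq\mathsf v}2\ind_{M=0}+\sum_{j<j_*}\delta_j\Big(\mu_{a_j}-\frac1{8\pi a_j}\int V_{a_j}^2\Big)-\frac2{\Lambda^2}.
\]
By \eqref{eq:EL}, the bracket equals $\cE(a_j)$. The interval $[u(n_{j+1}),u(n_j)]$ has length $\delta_j$, and $a_j\ge\bq/(u+2k_0\log\Lambda)$ for $u$ in it. These intervals cover $[\vartheta+1,\vartheta+\Lambda-7k_0\log\Lambda]$. A shift of $u$ by $2k_0\log\Lambda$ completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Moments and tails}

\begin{proof}[Proof of Theorem~\ref{thm:mom}]
For $\bq\le L^4$, combine Theorems~\ref{thm:ub} and \ref{thm:lb} with Lemma~\ref{lem:few}. For $\bq\ge L^4$ we have $\cG\le C\sqrt{\bq L}=o(\beta^2\bq)$, so $\Phi_N(\bq)\sim c_\star\beta^2\bq/2$. The lower bound then follows from \eqref{eq:holder} and \eqref{eq:first} with $X=X_{\rm in}$. The upper bound follows from the case $\bq=L^4$ and the monotonicity in Theorem~C.
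\end{proof}

\begin{lemma}\label{lem:GE}
Let $\xi_N$ be real random variables and let $s_N\to\infty$. Suppose that $s_N^{-1}\log\bbE e^{s_Nx\xi_N}\to xh(x)$ for all $x>0$, where $h$ is concave, $h(0+)=0$ and $h(\infty)=\infty$. Then for all $y>0$,
\[
 s_N^{-1}\log\bbP(\xi_N\ge y)\longrightarrow-\sup_{x>0}x\big(y-h(x)\big).
\]
\end{lemma}

\begin{proof}
The function $xh(x)$ is convex, being a limit of convex functions. Since $h$ is concave, the left derivative of $xh(x)$ is at least its right derivative. It is therefore differentiable on $(0,\infty)$, and its right derivative at $0$ vanishes.

By Chernoff's bound, $\xi_N\vee0\to0$ in probability. So the limiting logarithmic moment generating function of $\xi_N\vee0$ is $xh(x)$ for $x>0$ and $0$ for $x\le0$. It is finite and differentiable on $\bbR$, and the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} applies. Since $h(\infty)=\infty$, the rate function is finite on $(0,\infty)$, and so it is continuous there. It is also nondecreasing there, which gives the claim.
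\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Define $q_*$ by $\Phi_N(q_*)=t$. By concavity, $q_*\ge t/\Phi_N(1)\to\infty$. The functions $h_N(x):=\Phi_N(q_*x)/t$ are concave and increasing. Since $\cE(a)\asymp\min(a,\sqrt a)$, they satisfy
\[
 c\min(x,\sqrt x)\le h_N(x)\le C\max(x,\sqrt x).
\]
Every subsequence thus has a further subsequence along which $h_N$ converges locally uniformly to some $h$. Along it, Theorem~\ref{thm:mom} shows that Lemma~\ref{lem:GE} applies with $\xi_N=-t^{-1}\log Z_N$ and $s_N=q_*t$. Moreover
\[
 I_N(t)/s_N=\sup_{x>0}x\big(1-h_N(x+1/q_*)\big)\longrightarrow\sup_{x>0}x\big(1-h(x)\big)>0.
\]
Taking $y=1$ in the lemma proves the first assertion.

For the explicit regimes, note that $\Theta=L/\hb^2+O(1)$. Lemma~\ref{lem:gp}(i) gives
\[
 \Phi_N(x)\sim\begin{cases}
 \lambda^2x/2,&1\le x\ll L,\text{ subcritical regime},\\
 \frac x2\log(L/x),&1\le x\ll L,\text{ critical window},\\
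 L\,\mathsf f_{\hb}(\alpha),&x\sim\alpha L,\\
 \frac4{3\hb}\big(1-\sqrt{1-\hb^2}\big)\sqrt{xL},&L\ll x\ll L^3,\\
 c_\star\beta^2x/2,&x\gg L^3.
 \end{cases}
\]
In the first, second and fifth cases $h(x)=x$, so $I_N(t)\sim q_*t/4$. In the fourth case $h(x)=\sqrt x$, so $I_N(t)\sim4q_*t/27$. The third case gives $J_{\hb}$ directly. Solving for $q_*$ yields the stated formulas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shf}]
Fix a small $r$, and let $M=\lfloor rn\rfloor$ and $N=\lfloor(1+r)n\rfloor$. Choose $\beta$ in the critical window corresponding to $\theta$, so that $\Theta-\log n$ converges. By \cite[Theorem 1.1]{CSZ23}, the diffusively rescaled point-to-point partition functions converge in law to $\mathscr Z^\theta$ in the vague topology. Their means are random walk kernels. So the local limit theorem and an $L^1$ truncation show that $Z_{M,N}\to\mathscr Z_r$ in law as $n\to\infty$.

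Let $q=\alpha\log(1/r)$. For large $n$ we are in case (II), both for $q$ and for $2q$. Here $\Lambda\to\log(1+1/r)$, and $\vartheta$ is bounded uniformly in $r$. Theorem~\ref{thm:ub} at order $2q$ shows that $Z_{M,N}^{-q}$ is uniformly integrable in $n$. Hence Theorems~\ref{thm:ub} and \ref{thm:lb} pass to the limit. Letting $r\to0$ gives the first claim. The second follows from Lemma~\ref{lem:GE} with $h=\mathsf f_1$.
\end{proof}

\subsection{The log-normal threshold}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
Here $\vartheta\asymp\Theta\asymp L$ and $\log(\Theta/\vartheta)=\lambda^2+O(1/L)$. The lower bound follows from Theorem~\ref{thm:lb} and the inequality $\cE(a)\ge a/2-Ca^2$.

For the upper bound we use Proposition~\ref{prop:ent} with a law close to $\sfP$. Let $\eta\in(0,1)$. On each dyadic block $(d,2d]$ with $d=2^k\ge L^4$, give the first coordinate of the walk the constant drift $\xi_k\sqrt{\eta/d}$, where the $\xi_k$ are independent fair signs. Call the resulting law $\nu$. The density of one block has second moment $\frac12[(1+\eta/d)^d+(1-\eta/d)^d]\le\cosh\eta$ under $\sfP$. Relative entropy is at most the logarithm of this moment, so $\Ent(\nu\,|\,\sfP)\le L\eta^2$.

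Given the signs, the steps are independent. Lemma~\ref{lem:llt} gives, for all $m<n$,
\[
 \pi P(S_n=S_n'\,|\,\cF_m)\le K(m,n):=\frac{1+CL^{-4}+C(n-m)^{-1/2}}{n-m}.
\]
Call $(m,n)$ long if $n>L^6(m\vee1)$. The last complete dyadic block before $n$ then lies after $m$, and it has length $d\ge n/4$. Flipping its sign for $S$ moves the conditional mean of $S_n-S_n'$ by $2\sqrt{\eta d}$. So that mean has length at least $\sqrt{\eta d}$ with conditional probability at least $\frac12$. By Lemma~\ref{lem:llt}, the hypotheses of Lemma~\ref{lem:ren} on $\bar\kappa_n$ hold with
\[
 \pi n\bar\kappa_n=1-c\eta+CL^{-3}\quad(n>L^6),\qquad\pi n\bar\kappa_n=C\quad(n\le L^6).
\]

Take $f(m)=1/(u(m)-7\log L)$. Then $f(n)/f(m)\le1+C\log(n/m)/L$. Summing over short pairs,
\[
 \sum_nK(m,n)\le\log m+6\log L+C,\qquad\sum_nK(m,n)\log\frac nm\le C\log^2L.
\]
Hence $\mathcal Kf(m)\le(\log m+7\log L)f(m)$, that is, $(\Theta-\mathcal K)f\ge1$. Lemma~\ref{lem:ren} and Proposition~\ref{prop:ent} give
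\[
 \frac1q\log\bbE[Z_N^{-q}]\le L\eta^2+\frac{\bq}2\Big((1-c\eta)\lambda^2+\frac{C\log L}L\Big).
\]
The choice $\eta=c'\bq/L$, with $c'$ small, proves the upper bound.

The two bounds give the last assertion for $q_N\le L$. For $q_N>L$, Theorem~C gives $\log\mathcal R_N(q_N)\le\log\mathcal R_N(L)\to-\infty$.
\end{proof}

\appendix
\section{Auxiliary results for the upper bound}

\begin{lemma}\label{lem:llt}
Let $X$ and $X'$ be sums of $j$ steps in $\{-1,1\}^2$. Suppose that all $4j$ coordinates are independent, with means of modulus at most $b\le1-\eps$. Then, uniformly in $z\in2\bbZ^2$,
\[
 \pi j\,P(X-X'=z)=\exp\Big(-\frac{|z-E(X-X')|^2}{4j}\Big)+O_\eps\big(b^2+j^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Each coordinate of $X-X'$ equals $2\Sigma-2j$, where $\Sigma$ is a sum of $2j$ independent Bernoulli variables. Its variance $s^2$ lies in $[(1-b^2)j/2,\,j/2]$. The characteristic function of $\Sigma-E\Sigma$ is at most $e^{-cs^2\tau^2}$ in modulus for $|\tau|\le\pi$. For $|\tau|\le cs^{-2/3}$ it equals $e^{-s^2\tau^2/2}(1+O(s^2|\tau|^3))$. By Fourier inversion, $P(\Sigma=k)$ differs from the corresponding Gaussian density by $O(s^{-2})$. Replacing $s^2$ by $j/2$ changes that density by $O_\eps(b^2j^{-1/2})$. Now multiply the estimates for the two coordinates.
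\end{proof}

\begin{lemma}\label{lem:mix}
Let $\xi$ have a density $\rho$ supported in $[-R,R]^2$, and let $c_1,\dots,c_j\in(0,b/R]$ with $b\le1$. Given $\xi$, let $X$ be a sum of independent steps in $\{-1,1\}^2$ with independent coordinates and means $c_i\xi$. Then
\[
 \sum_xP(X=x)^2\le\frac{4(1+b)^2}{(c_1+\dots+c_j)^2}\int\rho^2.
\]
\end{lemma}

\begin{proof}
Consider one coordinate, with means $c_i\tau$ and $|\tau|\le R$. Let $\Sigma$ be the number of positive steps, and let $\Sigma_i$ be that number with step $i$ left out. Then
\[
 \partial_\tau P_\tau(\Sigma\ge k)=\frac12\sum_ic_iP_\tau(\Sigma_i=k-1),\qquad
 P_\tau(\Sigma=k)\le\frac{1+b}2P_\tau\big(\Sigma_i\in\{k-1,k\}\big).
\]
Hence $(\sum_ic_i)P_\tau(\Sigma=k)\le(1+b)\,\partial_\tau[P_\tau(\Sigma\ge k)+P_\tau(\Sigma\ge k+1)]$. Integrating in both coordinates gives
\[
 \int_{[-R,R]^2}P_\xi(X=x)\,\dd\xi\le\frac{4(1+b)^2}{(\sum_ic_i)^2}.
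\]
By the Cauchy--Schwarz inequality, $P(X=x)^2$ is at most this integral times $\int\rho(\xi)^2P_\xi(X=x)\dd\xi$. Now sum over $x$.
\end{proof}

\section{Auxiliary results for the lower bound}

In this appendix the walks start at time $0$ from points of $2\bbZ^2$, shown as subscripts, and $\sfL^{i,j}:=\sfL^{i,j}_{0,\ell}$. The proof uses the usual collision expansion, as in \cite{CSZ19,CZ1,Liu}.

\begin{lemma}\label{lem:23}
There are absolute constants $C_2,C_3$ such that the following holds whenever $u(\ell)\ge C_3$. We have $\sfE_{0,x}[e^{\beta^2\sfL^{1,2}}-1]=\chi\,\varpi(x)$, where $\varpi$ is a convex combination of $p_2,p_4,\dots,p_{2\ell}$ and $\chi\ge\pi\ell/(u(\ell)+C_2)$. Moreover
\begin{equation}\label{eq:three}
 \sum_{x,x'}\sfE_{0,x,x'}\Big[\big(e^{\beta^2\sfL^{1,2}}-1\big)\big(e^{\beta^2\sfL^{1,3}}-1\big)e^{\beta^2\sfL^{2,3}}\Big]\le C_3\ell^2.
\end{equation}
\end{lemma}

\begin{proof}
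\emph{Two walks.} Decomposing according to the first selected collision gives
\[
 \sfE_{0,x}[e^{\beta^2\sfL^{1,2}}-1]=\sum_{m=1}^\ell p_{2m}(x)\,\sigma^2\bbE[Z_{\ell-m}^2],\qquad\text{so}\qquad\chi=\sum_{m=0}^{\ell-1}\sigma^2\bbE[Z_m^2].
\]
For $m\ge1$, $\bbE[Z_m^2]$ is the sum of $\prod_i\sigma^2p_{2d_i}(0)$ over finite sequences of gaps $d_i\ge1$ with $\sum_id_i\le m$. The sequences with all $d_i\le m$ have total weight $G:=1/(1-\sigma^2R_m)$. By Markov's inequality and $d\,p_{2d}(0)\le1/\pi$, those among them with $\sum_id_i>m$ have weight at most $G^2\sigma^2/\pi$. Since $\sigma^2G=\pi/(u(m)+O(1))$, we get $\sigma^2\bbE[Z_m^2]\ge\pi/(u(m\vee1)+C)$. This also holds for $m=0$. The average of $u(m\vee1)$ over $m<\ell$ is $u(\ell)+O(1)$, so Jensen's inequality gives the bound on $\chi$.

\emph{Three walks.} Let $\mathcal C$ be the event that the pairs that collide form a connected graph on $\{1,2,3\}$. The left side of \eqref{eq:three} is at most
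\[
 \sum_{x,x'}\sfE_{0,x,x'}\big[e^{\beta^2(\sfL^{1,2}+\sfL^{1,3}+\sfL^{2,3})}\ind_{\mathcal C}\big].
\]
By translation invariance, we may fix any one starting point and sum over the other two. At each time, either $0$, $1$ or $3$ pairs collide. So the exponential is at most
\[
 \prod_{n\le\ell}\Big(1+\tilde\sigma^2\sum_{i<j}\ind_{S^i_n=S^j_n}\Big),\qquad\tilde\sigma^2:=\frac{e^{3\beta^2}-1}3,\qquad\frac\pi{\tilde\sigma^2}=\Theta+O(1).
\]
Expand this product, and group consecutive selections of the same pair into runs. Given its first collision, a run has total weight at most $g:=\tilde\sigma^2/(1-\tilde\sigma^2R_\ell)=\pi/(u(\ell)+O(1))$.

Summing over the starting point of a walk that must visit a given site at a given time produces a factor $1$. A union bound on $\mathcal C$ therefore shows that the term with no run contributes at most $3\ell^2$. In the same way, the terms with one run contribute at most $6g\ell^2$.

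For $m\ge2$ runs we drop $\ind_{\mathcal C}$. There are $3\cdot2^{m-1}$ choices of pairs. Let $d_r\in[1,\ell]$ be the gap before run $r$, and sum over positions from the last run backwards. For $r\ge3$, one walk of run $r$ was last selected in run $r-2$. So the first collision of run $r$ contributes at most $C/(d_r+d_{r-1})$. For $r=1,2$ it contributes $1$, after summation over a starting point. The total is at most
\[
 3\cdot2^{m-1}g^m\sum_{d_1,\dots,d_m\le\ell}\ \prod_{r=3}^m\frac C{d_r+d_{r-1}}\le3\cdot2^{m-1}g^m(C\pi)^{m-2}\ell^2,
\]
by Hilbert's inequality. These bounds sum to at most $\ell^2$ when $C_3$ is large.
\end{proof}

\end{document}
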